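\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{addendum}{Addendum}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Homological growth without entropy]{Homological growth without entropy on aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Katok's conjecture that the entropy inequality of Shub holds for all continuous maps of closed manifolds covered by Euclidean space. In our examples the action on the second homology group grows exponentially, although every orbit reaches a fixed point in finite time.
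\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homology vs.\ entropy for continuous maps}

Let $F$ be a self-map of a closed manifold $M$, and let $\spr(F_*)$ be the spectral radius of its action on homology. Shub \cite{Shub} asked when the inequality
\begin{equation}\label{EC}
h_{top}(F)\ \geq\ \log \spr(F_*)
\end{equation}
holds. Yomdin \cite{Yomdin} proved it for $C^\infty$ maps. For maps that are only continuous, Manning \cite{Manning} showed that the entropy dominates the growth on the first homology group. In higher degree the inequality can fail. Shub described a degree two map of the sphere that pushes every point from one pole towards the other, and Pugh \cite{Pugh} gave an example which is a homeomorphism.

In Shub's example the growth is carried by an essential sphere, which the fundamental group does not see. On an aspherical manifold the action on homology is determined by the action on the fundamental group, so one may hope that continuity is enough. Misiurewicz and Przytycki \cite{MiP} confirmed this for tori, and in 1977 Katok \cite{Katok} proposed the following.

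\begin{conj}[Katok]
If the universal cover of a closed manifold $M$ is homeomorphic to a Euclidean space, then \eqref{EC} holds for every continuous map $F:M\to M$.
\end{conj}

Marzantowicz and Przytycki proved the conjecture for nilmanifolds and infra-nilmanifolds, and for certain maps of solvmanifolds \cite{MaP1,MaP2}. To our knowledge these are the closest earlier results, and no counterexample was known, even among finite aspherical complexes. This note gives one.

Our construction may be compared with an argument of Potrie \cite[Section 3]{Potrie} about partially hyperbolic diffeomorphisms of $\TT^3$ isotopic to Anosov. Given an attracting region $U$, he determines how much of the first homology is carried by $\overline U$ and by its complement. He then applies Manning's theorem to each side separately. In his setting both sides carry all of it, and this forces entropy on both the attractor and the repeller.

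Our examples have a similar splitting, with the opposite outcome. Suppose that the attracting side has zero entropy. Then an expanded homology class on the frontier of $U$ has to die in $U$. If the repelling side is contractible, the class dies there as well, and it reappears one degree higher in the whole space at no cost in entropy. The real work is to arrange this situation in an aspherical space.

\subsection{Statement of the results}

A connected complex is \emph{aspherical} if its universal cover is contractible. Homology is taken with complex coefficients. An \emph{algebraic unit} is a root of a monic integer polynomial with constant term $\pm1$, for instance the golden ratio.

\begin{mainthm}
Let $n\geq 4$ and let $\lambda$ be an algebraic unit with $|\lambda|>1$. There are a closed aspherical $n$-manifold $M$ and a continuous map $F:M\to M$ with the following properties.
\begin{itemize}
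\item[(a)] $F$ has finitely many fixed points, and every orbit reaches one of them after finitely many iterates. In particular $h_{top}(F)=0$.
\item[(b)] $\lambda$ is an eigenvalue of $F_*$ on $H_k(M)$ for every $2\leq k\leq n-2$.
\item[(c)] If $n\geq5$, the universal cover of $M$ is homeomorphic to $\RR^n$.
\end{itemize}
\end{mainthm}

Thus Katok's conjecture is false in every dimension $n\geq5$, and its version for aspherical manifolds is false in dimension $4$ too. By Manning's theorem, $k=2$ is the lowest degree in which this can happen.

The map $F$ is neither invertible nor claimed to be differentiable. It is obtained from a map of an explicit $2$-complex, which for the golden ratio comes from a presentation with $22$ generators and $44$ relators. The next statement describes that map.

\begin{addendum}
The manifold $M$ retracts onto a finite aspherical $2$-complex $X$, and $f=F|_X$ is a homotopy equivalence of $X$. Moreover:
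\begin{itemize}
\item[(a)] word lengths in $\pi_1(X)$ grow at most linearly under iteration of $f$;
\item[(b)] the Nielsen numbers of the iterates $f^m$ are bounded, while their Lefschetz numbers satisfy $\limsup |L(f^m)|^{1/m}\geq|\lambda|$;
\item[(c)] the Dehn function of $\pi_1(X)$ is at least exponential, so $M$ carries no metric of non-positive curvature.
\end{itemize}
\end{addendum}

Ivanov \cite{Ivanov} bounded the entropy from below by the growth of the Nielsen numbers, and one of the arguments in \cite{MaP1} follows this route. Item (b) shows where that route breaks down on general aspherical spaces.

Several ingredients are borrowed. Hiding growth at the apex of a cone is the device of Shub and Pugh. Deducing an infinite family of relations from finitely many by conjugation goes back to Higman \cite{Higman}. We do it with the subgroups of products of free groups studied in \cite{Stallings63,BR}. The passage from complexes to closed manifolds is the reflection group trick of Davis \cite{Davis83}.

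\subsection{Plan of the paper}
Section \ref{S.prelim} collects the known results that we need. Section \ref{S.cones} treats attracting regions whose complement is a cone, and constructs $X$ and $f$. In Section \ref{S.asph} we show that $X$ is aspherical and deduce the Main Theorem. Section \ref{S.growth} contains the proof of the Addendum and two questions.

\section{Some preliminaries}\label{S.prelim}

\subsection{Eventually fixed maps}

Call a continuous self-map of a compact metric space \emph{eventually fixed} if it has finitely many fixed points and every orbit reaches one of them in finite time. By Poincar\'e recurrence, every invariant probability of such a map is supported on the fixed points. The variational principle then shows that the topological entropy is zero. A product of finitely many eventually fixed maps is eventually fixed.

\begin{lem}\label{L.retract}
Let $\rho:M\to X$ be a retraction of a compact metric space onto a subspace, and let $f:X\to X$ be eventually fixed. Then $F=f\circ\rho:M\to M$ is eventually fixed, and every eigenvalue of $f_*$ on $H_k(X)$ is an eigenvalue of $F_*$ on $H_k(M)$.
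\end{lem}

\begin{proof}
We have $F(M)\subset X$ and $F|_X=f$, and the inclusion of a retract is injective in homology.
\end{proof}

\subsection{Entropy and the first homology group}

\begin{thm}[\cite{Manning}, see also {\cite[Section 8.1]{KH}}]\label{T.manning}
If $T$ is a continuous self-map of a compact manifold $N$, possibly with boundary, then $h_{top}(T)\geq\log\spr(T_*|_{H_1(N)})$.
\end{thm}

A finite polyhedron is a retract of its regular neighborhood in a Euclidean space. Lemma \ref{L.retract} therefore gives the following.

\begin{cor}\label{C.manning}
An eventually fixed map of a finite polyhedron $Y$ has no eigenvalue of modulus larger than one on $H_1(Y)$.
\end{cor}

\subsection{Aspherical complexes}\label{SS.asph}

A \emph{rose} is a wedge of circles. We write $\langle\mathcal G\mid\mathcal R\rangle$ for the $2$-complex of a possibly infinite presentation: a rose with one petal for each generator, and one $2$-cell for each relator. Our convention for commutators is $[u,v]=uvu^{-1}v^{-1}$.

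The homotopy type of $\langle\mathcal G\mid\mathcal R\rangle$ does not change if the relators are replaced by conjugates, or if they are rewritten in another basis of the free group. In particular, suppose that the relators form part of a free basis. Then the complex is homotopy equivalent to the rose on the remaining elements of that basis, and so it is aspherical.

We also use the following form of a theorem of J.~H.~C.~Whitehead; see \cite[Proposition 3.6]{SW} or \cite[Theorem 1B.11]{Hatcher}.

\begin{thm}\label{T.graph}
Consider a connected graph of spaces whose vertex and edge spaces are aspherical CW complexes, and whose attaching maps are injective on fundamental groups. Then the total space is aspherical, and the fundamental group of each vertex space injects into that of the total space.
\end{thm}

If $N$ is a subcomplex of $Z$ and $\theta:N\to B$ is cellular, then the adjunction space $Z\cup_\theta B$ is homotopy equivalent to the double mapping cylinder. So the theorem applies to $Z\cup_\theta B$ whenever $N$, $Z$ and $B$ are aspherical and $\pi_1(N)$ injects into both $\pi_1(Z)$ and $\pi_1(B)$.

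\subsection{From complexes to closed manifolds}

\begin{thm}[\cite{Davis83}, {\cite[Section 11.1]{Davis08}}]\label{T.davis}
Every compact aspherical PL manifold with boundary embeds as a retract in a closed aspherical PL manifold of the same dimension.
\end{thm}

\begin{thm}[\cite{Stallings62}]\label{T.stallings}
If $V$ is a contractible open PL manifold, $q\geq1$ and $\dim V+q\geq5$, then $V\times\RR^q$ is homeomorphic to a Euclidean space.
\end{thm}

The next consequence is standard.

\begin{cor}\label{C.four}
Every finite aspherical polyhedron $X$ of dimension $2$ embeds as a retract in a closed aspherical PL $4$-manifold.
\end{cor}

\begin{proof}
Triangulate $X$, send its vertices to generic points of $\RR^4$ and extend linearly. Two simplices that meet have at most five vertices between them, so the map is injective on their union. It fails to be an embedding only at finitely many transverse double points between interiors of triangles.

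Take a thin regular neighborhood of the image which, near each double point, has the form $(D^2\times\varepsilon D^2)\cup(\varepsilon D^2\times D^2)$. Replace each such union by the disjoint union of its two pieces. The result is a compact PL $4$-manifold that deformation retracts onto a copy of $X$. It is aspherical, so Theorem \ref{T.davis} applies.
\end{proof}

\section{Attracting regions and cones}\label{S.cones}

\subsection{A repeller reduced to a point}

Let $Y$ and $C$ be finite polyhedra, and let $g:Y\to Y$, $\psi:C\to C$ and $\iota:C\to Y$ be continuous. Suppose that we are given a homotopy $H:C\times[0,1]\to Y$ from $\iota\circ\psi$ to $g\circ\iota$.

Let $X$ be the mapping cone of $\iota$. It is obtained from $Y\sqcup(C\times[0,1])$ by collapsing $C\times\{0\}$ to a point, the \emph{apex}, and identifying $(c,1)$ with $\iota(c)$. Extend $g$ to a continuous map $f:X\to X$ by
\begin{equation}\label{E.cone}
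f(c,t)=\begin{cases}(\psi(c),2t)&\text{if } t\leq 1/2,\\ H(c,2t-1)&\text{if } t\geq 1/2.\end{cases}
\end{equation}
The open set $U=Y\cup\{t>1/2\}$ satisfies $f(\overline U)\subset Y\subset U$, so it is an attracting region. It has the homotopy type of $Y$, and its complement is a cone.

\begin{prop}\label{P.cone}
Assume that $g$ is eventually fixed. Then $f$ is eventually fixed, and its action on $H_k(X,Y)\cong\widetilde H_{k-1}(C)$ is $\psi_*$. Every eigenvalue of $\psi_*$ on $H_1(C)$ of modulus larger than one is an eigenvalue of $f_*$ on $H_2(X)$.
\end{prop}

\begin{proof}
The apex is fixed. At any other point of the cone, the coordinate $t$ doubles until the orbit enters $Y$. Hence $f$ is eventually fixed, with one more fixed point than $g$. The quotient $X/Y$ is the suspension of $C$, and the map induced on it by $f$ is homotopic to the suspension of $\psi$. This gives the action on $H_k(X,Y)$.

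Now consider the exact sequence
$$H_2(X)\longrightarrow H_2(X,Y)\longrightarrow H_1(Y),$$
whose maps commute with $f_*$. Let $v\in H_2(X,Y)$ be an eigenvector with eigenvalue $\mu$, where $|\mu|>1$. As in \cite[Section 3]{Potrie}, we apply Manning's inequality to the attracting side alone. By Corollary \ref{C.manning}, the image of $v$ in $H_1(Y)$ vanishes. So $v$ lies in the image of $H_2(X)$, and $\mu$ is an eigenvalue on $H_2(X)$.
\end{proof}

\begin{rem}\label{R.naive}
Let $\psi$ be a homotopy equivalence of a rose $C$, with an eigenvalue of modulus larger than one. The obvious choice for $Y$ is the mapping torus of $\psi$, with $g$ homotopic to the identity. The resulting $X$ has $\pi_1(X)=\ZZ$ and $H_2(X)\neq0$, so it is not aspherical. The trouble is that a single element of $\pi_1(Y)$ conjugates $\iota$ to $\iota\circ\psi$.

We avoid this by cutting the homotopy from $\iota\circ\psi$ to $g\circ\iota$ into triangles. The map $g$ will act on each triangle as a conjugation, with a different conjugating element for each triangle.
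\end{rem}

\subsection{The presentation}\label{SS.pres}

For the rest of the paper we fix $\lambda$ and a polynomial
$$P(T)=T^d-c_{d-1}T^{d-1}-\dots-c_1T-c_0,\qquad c_i\in\ZZ,\quad c_0=\pm1,$$
with $P(\lambda)=0$. Take letters $a_i,b_i$ for $i\in\ZZ$, and put
$$r_i=a_ib_i^{-1},\qquad w_i=r_{i+d-1}^{c_{d-1}}\cdots r_{i+1}^{c_1}\,r_i^{c_0}\,r_{i+d}^{-1}.$$
Spell $w_0$ as $y^1_0y^2_0\cdots y^\ell_0$, where each $y^j_0$ is one of the letters $a_m^{\pm1}$, $b_m^{\pm1}$. Note that $\ell\geq4$. Let $y^j_i$ be the letter obtained from $y^j_0$ by adding $i$ to its index, so that $w_i=y^1_i\cdots y^\ell_i$.

Take further letters $e^j_i$ for $j\in\ZZ/\ell\ZZ$ and $i\in\ZZ$, and define the \emph{triangles}
$$t^j_i=e^j_i\,y^j_i\,(e^{j+1}_i)^{-1}.$$
Their product telescopes:
\begin{equation}\label{E.tele}
t^1_it^2_i\cdots t^\ell_i=e^1_i\,w_i\,(e^1_i)^{-1}.
\end{equation}

The letters fall into \emph{families} $(x_i)_{i\in\ZZ}$, indexed by $x\in\cE=\{a,b,e^1,\dots,e^\ell\}$. Let $\FF$ be the free group on all these letters. Write $x\sim j$ if the family $x$ occurs in $t^j_0$. For each $j$ there are exactly three such families: $e^j$, $e^{j+1}$, and one of $a$ and $b$.

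Let $\mathcal G$ be the finite set consisting of two generators $x$ and $s_x$ for each $x\in\cE$, and one generator $p_j$ for each $j\in\ZZ/\ell\ZZ$. We regard elements of $\FF$ as words in $\mathcal G$ through the substitution
\begin{equation}\label{E.subst}
x_i\longmapsto s_x^{\,i}\,x\,s_x^{-i}.
\end{equation}
The relators are:
\begin{itemize}
\item[(R1)] $[s_x,p_j]$ for $x\sim j$;
\item[(R2)] $[s_x^{-1}p_j,x]$ for $x\sim j$;
\item[(R3)] $t^j_0$ for $j\in\ZZ/\ell\ZZ$;
\item[(R4)] $r_0,\dots,r_{d-1}$.
\end{itemize}
Let $K=\langle\mathcal G\mid \text{(R1)--(R4)}\rangle$ and $K_0=\langle\mathcal G\mid \text{(R1)--(R3)}\rangle$. For the golden ratio one has $d=2$, $w_0=a_1b_1^{-1}a_0b_0^{-1}b_2a_2^{-1}$ and $\ell=6$.

The relations (R1) and (R2) for a pair $x\sim j$ imply that
\begin{equation}\label{E.shift}
p_j\,x_i\,p_j^{-1}=x_{i+1}\qquad\text{for all } i\in\ZZ.
\end{equation}
Indeed, (R2) gives $p_jxp_j^{-1}=s_xxs_x^{-1}$, and (R1) says that $p_j$ commutes with $s_x$. Hence $t^j_i=p_j^{\,i}\,t^j_0\,p_j^{-i}$ modulo (R1) and (R2). Together with \eqref{E.tele}, this yields
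\begin{equation}\label{E.w}
t^j_i=1\quad\text{and}\quad w_i=1\quad\text{in }\pi_1(K_0),\text{ for all } i \text{ and } j.
\end{equation}

\subsection{The map}

Let $\varphi$ be the automorphism of the free group on $\mathcal G$ that fixes every $s_x$ and every $p_j$ and sends $x$ to $s_xxs_x^{-1}$. Thus $\varphi(x_i)=x_{i+1}$.

\begin{lem}\label{L.K0}
There is an eventually fixed map $g:K_0\to K_0$ that fixes the vertex, preserves the $1$-skeleton, and induces $\varphi$ on the fundamental group of the $1$-skeleton.
\end{lem}

\begin{proof}
Start with the vertex and add the cells one at a time. View each cell as the cone over $C=S^0$ or $C=S^1$, and extend the map by \eqref{E.cone} with $\psi$ the identity. By Proposition \ref{P.cone}, the map is eventually fixed at every stage. We only have to provide the homotopy $H$ each time.

First add the petals $s_x$ and $p_j$, with $H$ constant. Next add the petals $x$, with $H$ running along $s_x^{-1}$ at both points of $S^0$. The image of the petal $x$ is then $s_xxs_x^{-1}$, so the map of the rose induces $\varphi$.

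For a $2$-cell with relator $R$, the homotopy exists provided that $\varphi(R)$ is conjugate to $R$ in the fundamental group of the complex built so far. Add the cells in the order (R1), (R2), (R3).
\begin{itemize}
\item The relators (R1) are fixed by $\varphi$.
\item Modulo (R1), the image of $[s_x^{-1}p_j,x]$ is $s_x[s_x^{-1}p_j,x]s_x^{-1}$.
\item Modulo (R1) and (R2), the image of $t^j_0$ is $t^j_1=p_jt^j_0p_j^{-1}$.\qedhere
\end{itemize}
\end{proof}

The relators (R4) are added all at once. Let $C$ be a rose with $d$ petals $\gamma_0,\dots,\gamma_{d-1}$, and let $\iota:C\to K_0$ send $\gamma_i$ to the edge path $r_i$. Let $\psi:C\to C$ be the based map given by
$$\gamma_i\mapsto\gamma_{i+1}\quad(i<d-1),\qquad \gamma_{d-1}\mapsto\gamma_{d-1}^{c_{d-1}}\cdots\gamma_1^{c_1}\gamma_0^{c_0}.$$
It acts on $H_1(C)$ by the companion matrix $A$ of $P$.

We have $\varphi(r_i)=r_{i+1}$, and $w_0=1$ in $\pi_1(K_0)$ by \eqref{E.w}. So $g\circ\iota$ and $\iota\circ\psi$ induce the same homomorphism of fundamental groups. Since $C$ is a graph, they are homotopic.

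Define $X$ to be the mapping cone of $\iota$, and $f:X\to X$ to be the extension \eqref{E.cone} of $g$. All cells of $X$ are attached along edge paths, so $X$ is a finite polyhedron of dimension $2$. Collapsing the segment that joins the apex to the vertex of $K_0$ is a homotopy equivalence $X\to K$. Proposition \ref{P.cone} gives the following.

\begin{cor}\label{C.f}
The map $f$ is eventually fixed, and $\lambda$ is an eigenvalue of $f_*$ on $H_2(X)$.
\end{cor}

\section{Asphericity}\label{S.asph}

We show that $K$ is aspherical by assembling it from infinite complexes, for which Theorem \ref{T.graph} is easy to apply. Until the proof of Proposition \ref{P.asph}, the letters $x_i$ are treated as independent generators; the substitution \eqref{E.subst} is made only in that proof.

Consider first
$$\Sigma=\big\langle\, x_i\ (x\in\cE,\ i\in\ZZ)\ \big|\ t^j_i\ (j\in\ZZ/\ell\ZZ,\ i\in\ZZ),\ r_0,\dots,r_{d-1}\,\big\rangle .$$
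For each $j$, let $D_j\subset\Sigma$ be the subcomplex formed by the petals of the three families $x\sim j$ and the cells $t^j_i$, $i\in\ZZ$.

\begin{lem}\label{L.sigma}
The complexes $\Sigma$ and $D_j$ are aspherical, and each inclusion $D_j\subset\Sigma$ induces an isomorphism of fundamental groups. For each $x\in\cE$, the elements $x_i$, $i\in\ZZ$, freely generate a subgroup of $\pi_1(\Sigma)$.
\end{lem}

\begin{proof}
We claim that the relators of $\Sigma$, together with the letters $a_i$ and $e^1_i$, form a basis of $\FF$. To see this, modify the standard basis in four steps.
\begin{enumerate}
\item Replace each $b_i$ by $r_i$.
\item For $j=\ell-1,\ell-2,\dots,1$ in this order, replace each $e^{j+1}_i$ by $t^j_i$.
\item Replace the set $\{r_i\}_{i\in\ZZ}$ by $\{r_0,\dots,r_{d-1}\}\cup\{w_i\}_{i\in\ZZ}$.
\item Replace each $w_i$ by $t^\ell_i$.
\end{enumerate}
The first two steps clearly produce bases, and so does the fourth, by \eqref{E.tele}. For the third, note that $w_i$ involves only $r_i,\dots,r_{i+d}$, and that each of $r_i$ and $r_{i+d}$ occurs in it exactly once, because $c_0=\pm1$. So we may exchange $r_d,r_{d+1},\dots$ successively for $w_0,w_1,\dots$, and $r_{-1},r_{-2},\dots$ successively for $w_{-1},w_{-2},\dots$. This proves the claim.

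By Section \ref{SS.asph}, $\Sigma$ is aspherical and $\pi_1(\Sigma)$ is free on the $a_i$ and $e^1_i$. In this group every $w_i$ is trivial, and hence so is every $r_i$. Therefore $b_i=a_i$, and for $1\leq j\leq\ell$ the element
$$e^j_i=e^1_i\,y^1_i\cdots y^{j-1}_i$$
is $e^1_i$ times a word in the family $a$. Consequently, for each $j$ and each $z\in\{a,b\}$, the elements $e^j_i$ and $z_i$, $i\in\ZZ$, form a basis of $\pi_1(\Sigma)$. This gives the last assertion.

Finally, let $z\in\{a,b\}$ be the family with $z\sim j$. The relators $t^j_i$ of $D_j$, together with the letters $e^j_i$ and $z_i$, form a basis of the free group on the petals of $D_j$. So $D_j$ is aspherical and $\pi_1(D_j)$ is free on the $e^j_i$ and $z_i$. We have just seen that these map to a basis of $\pi_1(\Sigma)$.
\end{proof}

Next we bring in the generators $p_j$. Let
$$Z=\big\langle\, x_i,\ p_j\ \big|\ p_jx_ip_j^{-1}x_{i+1}^{-1}\ (x\sim j,\ i\in\ZZ),\ \ t^1_0,\dots,t^\ell_0,\ \ r_0,\dots,r_{d-1}\,\big\rangle ,$$
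where all letters $x_i$ and all $p_j$ are generators. For each $x\in\cE$, consider the subcomplex
$$N_x=\big\langle\, x_i\ (i\in\ZZ),\ p_j\ (x\sim j)\ \big|\ p_jx_ip_j^{-1}x_{i+1}^{-1}\,\big\rangle .$$
It is a graph of spaces whose vertex and edge spaces are roses, so it is aspherical. Writing $\FF(\cdot)$ for the free group on a set, we have
$$\pi_1(N_x)=\FF(x_i: i\in\ZZ)\rtimes\FF(p_j: x\sim j),$$
where each $p_j$ acts by shifting indices.

\begin{lem}\label{L.Z}
The complex $Z$ is aspherical, and $\pi_1(N_x)\to\pi_1(Z)$ is injective for every $x\in\cE$.
\end{lem}

\begin{proof}
Adding $1$ to the lower indices defines a cellular homeomorphism $\sigma$ of $D_j$. For each $j$, glue $D_j\times[0,1]$ to $\Sigma$ by identifying $(u,0)$ with $\sigma(u)$ and $(u,1)$ with $u$. Call the result $Z'$. By Lemma \ref{L.sigma} and Theorem \ref{T.graph}, $Z'$ is aspherical and $\pi_1(\Sigma)$ injects into $\pi_1(Z')$.

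The product of the vertex of $D_j$ with $[0,1]$ is a loop, which we call $p_j$. The cells $x_i\times[0,1]$ have boundary $p_jx_ip_j^{-1}x_{i+1}^{-1}$. So $Z$ is a subcomplex of $Z'$, and the remaining cells are the $2$-cells $t^j_i$ with $i\neq0$ and the $3$-cells $t^j_i\times[0,1]$.

The two ends of $t^j_i\times[0,1]$ are $t^j_i$ and $t^j_{i+1}$. Thus $Z'$ is obtained from $Z$ by a sequence of elementary expansions. For $i=0,1,2,\dots$ we add $t^j_i\times[0,1]$ with its free face $t^j_{i+1}$, and for $i=-1,-2,\dots$ we add it with its free face $t^j_i$. It follows that the inclusion $Z\subset Z'$ induces isomorphisms on all homotopy groups. So $Z$ is aspherical.

Killing all the letters $x_i$ defines a homomorphism from $\pi_1(Z)$ to the free group on the $p_j$. Hence the kernel of $\pi_1(N_x)\to\pi_1(Z)$ is contained in $\FF(x_i:i\in\ZZ)$. By Lemma \ref{L.sigma}, that group injects into $\pi_1(\Sigma)$, and therefore into $\pi_1(Z')=\pi_1(Z)$.
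\end{proof}

The complex $Z$ has only finitely many cells outside the $N_x$. The last step trades each $N_x$ for a finite complex.

\begin{prop}\label{P.asph}
The complex $K$, and hence $X$, is aspherical.
\end{prop}

\begin{proof}
For $x\in\cE$ let
$$B_x=\big\langle\, x,\ s_x,\ p_j\ (x\sim j)\ \big|\ [s_x,p_j],\ [s_x^{-1}p_j,x]\,\big\rangle .$$
Use $q_j=s_x^{-1}p_j$ in place of $p_j$ as a generator. Up to conjugation, the relators become $[s_x,q_j]$ and $[q_j,x]$. So $B_x$ is homotopy equivalent to a product of two roses. It is aspherical, and
$$\pi_1(B_x)=\FF(x,s_x)\times\FF(q_j:x\sim j).$$

By \eqref{E.shift}, there is a cellular map $\theta_x:N_x\to B_x$ which is the identity on the petals $p_j$ and is given by \eqref{E.subst} on the petals $x_i$. On fundamental groups it is
$$x_i\mapsto(s_x^{\,i}xs_x^{-i},1),\qquad p_j\mapsto(s_x,q_j).$$
The second coordinate shows that the kernel is contained in $\FF(x_i:i\in\ZZ)$. The conjugates $s_x^{\,i}xs_x^{-i}$ freely generate a subgroup of $\FF(x,s_x)$, so the kernel is trivial.

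Now adjoin the complexes $B_x$ to $Z$ along the maps $\theta_x$, one at a time. Two different complexes $N_x$ and $N_{x'}$ meet only in the vertex and some petals $p_j$, where $\theta_x$ is the identity. So each $N_{x'}$ that has not yet been used is still a subcomplex after each adjunction.

We claim that at every stage the space is aspherical and $\pi_1(Z)$ injects into its fundamental group. This holds at the start by Lemma \ref{L.Z}. If it holds at some stage, then the next group $\pi_1(N_x)$ injects into the current fundamental group, again by Lemma \ref{L.Z}. It also injects into $\pi_1(B_x)$. So Theorem \ref{T.graph} gives the claim at the next stage.

The final space consists of the complexes $B_x$, with the petals $p_j$ of the same name identified, and of the cells of $Z$ that lie in no $N_x$. The former provide the generators $\mathcal G$ and the relators (R1) and (R2). The latter are the cells $t^j_0$ and $r_0,\dots,r_{d-1}$, now attached through the substitution \eqref{E.subst}. These are (R3) and (R4), so the final space is $K$.
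\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{P.asph} and Corollary \ref{C.four}, there are a closed aspherical PL $4$-manifold $M_4$ containing $X$ and a retraction $\rho:M_4\to X$. By Corollary \ref{C.f} and Lemma \ref{L.retract}, the map $F_4=f\circ\rho$ is eventually fixed and has $\lambda$ as an eigenvalue on $H_2(M_4)$. This settles the case $n=4$.

For $n\geq5$, let $\tau$ be an eventually fixed circle map of degree one, such as the map of the petal $s_a$ in Lemma \ref{L.K0}. Put
$$M=M_4\times\TT^{n-4},\qquad F=F_4\times\tau\times\dots\times\tau .$$
Then $M$ is aspherical and $F$ is eventually fixed. By the K\"unneth formula, $H_k(M)$ contains the invariant subspace $H_2(M_4)\otimes H_{k-2}(\TT^{n-4})$, and $F_*$ acts as the identity on the second factor. That factor is non-zero for $2\leq k\leq n-2$, which proves (b). The universal cover of $M$ is $\widetilde M_4\times\RR^{n-4}$, so (c) follows from Theorem \ref{T.stallings}.
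\end{proof}

\section{Growth in the fundamental group}\label{S.growth}

\begin{proof}[Proof of the Addendum]
When $n\geq5$, identify $X$ with $X\times\{o\}$, where $o$ is a fixed point of $\tau\times\dots\times\tau$. In all cases $X$ is then a retract of $M$ and $F|_X=f$.

The map $f$ acts on $\pi_1(X)=\pi_1(K)$ through $\varphi$. In this group all the $t^j_i$ and $w_i$ are trivial by \eqref{E.w}. So are all the $r_i$, by step (3) in the proof of Lemma \ref{L.sigma}. Hence $\varphi^{-1}$ sends the relators (R3) and (R4) to trivial elements. It fixes the relators (R1), and modulo (R1) it sends each relator (R2) to a conjugate of itself. So $\varphi$ induces an automorphism of $\pi_1(X)$. Since $X$ is aspherical, $f$ is a homotopy equivalence. The word $\varphi^m(x)=s_x^{\,m}xs_x^{-m}$ has length $2m+1$ and the other generators are fixed, which gives (a).

Every periodic point of $f$ is fixed, so the Nielsen number of $f^m$ is at most the number of fixed points of $f$. Lefschetz numbers are additive over the cones used to build $X$. By Proposition \ref{P.cone}, each cell of $K_0$ contributes $(-1)^{\dim}$, and the last cone contributes $\tr A^m$. Thus
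$$L(f^m)=\chi(K_0)+\tr A^m .$$
Since $\limsup|\tr A^m|^{1/m}=\spr(A)\geq|\lambda|$, this proves (b).

For (c), consider the word $r_m$ with $m\geq0$, which has length at most $4m+2$. It bounds a disc in $X$, namely the image under $f^m$ of the cone over $\gamma_0$. The class of this disc in $H_2(X,K_0)\cong H_1(C)$ is $A^m\gamma_0$. As $\pi_2(X)=0$, every disc bounded by $r_m$ has this same class.

The linear form $\xi$ defined by $\xi(\gamma_i)=\lambda^i$ for $0\leq i<d$ satisfies $\xi\circ A=\lambda\xi$. Hence $\xi(A^m\gamma_0)=\lambda^m$. On the other hand, $|\xi|\leq|\lambda|^{d-1}$ on each cell (R4), and $\xi$ vanishes on the other cells. So any expression of $r_m$ as a product of conjugates of relators and their inverses has at least $|\lambda|^{m-d+1}$ factors. The Dehn function of $\pi_1(X)$ is therefore at least exponential.

The same then holds for $\pi_1(M)$, which retracts onto $\pi_1(X)$. The fundamental group of a closed manifold of non-positive curvature has at most quadratic Dehn function \cite[Chapter III.$\Gamma$]{BH}, so $M$ carries no such metric.
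\end{proof}

Two natural cases of the problem are not touched by the construction. Although $f$ is a homotopy equivalence of $X$, the map $F$ factors through a retraction and has degree zero.

\begin{quest}
Does \eqref{EC} hold for all homeomorphisms of closed aspherical manifolds?
\end{quest}

Also, the growth in our examples comes from short loops with exponentially large fillings, which cannot occur in non-positive curvature.

\begin{quest}
Does \eqref{EC} hold for all continuous maps of closed manifolds of non-positive curvature?
\end{quest}

\end{document}
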